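\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[letterpaper,text={6.75in,9.5in},centering]{geometry}

\newtheorem{Theorem}{Theorem}
\newtheorem{Hypothesis}{Hypothesis}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Proposition}[Lemma]{Proposition}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\rmO}{\mathrm{O}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Existence and stability of discrete shock profiles with arbitrary speed}
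\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The construction of travelling shock profiles for fully discrete approximations of systems of conservation laws faces two obstacles: the profile equation contains both advances and delays, and its linearization has small divisors. For this reason, profiles have been obtained only for rational or Diophantine speeds, with a bound on the shock strength that depends on the arithmetic of the speed. It is shown here that these restrictions are unnecessary. For dissipative first-order schemes, and for the Lax--Friedrichs scheme, every sufficiently weak genuinely nonlinear Lax shock has a continuous discrete profile. The same is true for spectrally stable shocks of any amplitude in the modified Lax--Friedrichs scheme with small mesh ratio. The profile is treated as a time-periodic viscous shock and decomposed into Floquet modes, for which resolvent bounds hold uniformly in the Floquet exponent. The profiles are nonlinearly stable under perturbations with square-summable primitives. Their tails lie in $L^2$, and an example shows that no smaller exponent is possible.
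\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

A shock-capturing scheme replaces a discontinuity by a thin layer that moves through the grid. The subject of this paper is whether this layer can be a travelling wave. Consider a system $u_t+f(u)_x=0$, with $u\in\R^N$ and $f$ smooth, and the conservative scheme
\begin{equation}\label{scheme}
u^{n+1}=u^n-\nabla\cF[u^n],\qquad
\nabla v(x):=v(x)-v(x-1),\qquad
\cF[v](x):=\lambda F(v(x-r),\dots,v(x+r)),
\end{equation}
where $\lambda=\Delta t/\Delta x$ and $F(u,\dots,u)=f(u)$. Let $(u_-,u_+)$ be a shock with speed $s$, so that $\eta:=\lambda s$ is the number of cells it crosses per time step. A \emph{discrete profile} of this shock is a continuous function $U:\R\to\R^N$ with
\begin{equation}\label{profile}
U(x-\eta)=U(x)-\nabla\cF[U](x),\qquad \lim_{x\to\pm\infty}U(x)=u_\pm.
\end{equation}
It provides the exact solutions $u^n_j=U(j+\theta-n\eta)$ of \eqref{scheme}, for all $\theta\in\R$.

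For monotone approximations of scalar equations, profiles exist for all speeds; see \cite{Jennings,Serre07}. For systems, the known results depend on the arithmetic of $\eta$. Majda and Ralston \cite{MR} constructed profiles of weak shocks on the lattice $\Z+\eta\Z$ when $\eta$ is rational; see also \cite{Michelson}. They use a center manifold for a map whose dimension grows with the denominator of $\eta$, and the admissible strength depends on this denominator. Liu and Yu \cite{LY1} treated Diophantine $\eta$, with an admissible strength that depends on the Diophantine constants. Given a scheme, neither result covers all shocks in a neighborhood of a given state, however small.

The difficulty is not merely technical. Serre \cite{Serre96,Serre07} showed that profiles cannot, in general, depend regularly on $\eta$ in the space $BV$. Baiti, Bressan and Jenssen \cite{BBJ1} exhibited the long oscillatory tails that are responsible. To our knowledge, it has remained open whether all weak shocks have profiles, and in particular whether profiles exist for Liouville speeds; \cite{Serre07} surveys this problem. We answer both questions affirmatively.

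The idea comes from the work of Beck, Sandstede and Zumbrun \cite{BSZ} on time-periodic viscous shocks. They split the linearized problem into Floquet modes, regard the result as a differential equation in the spatial variable, and bound the resolvent kernel uniformly as the Floquet exponent approaches the essential spectrum at the origin. A moving discrete shock is also a pulsating layer, because its position relative to the grid changes periodically. Its small divisors are the Floquet exponents that come close to the origin, and uniform bounds make them harmless.

Our hypotheses concern a single state $u_*\in\R^N$.

\begin{Hypothesis}\label{H1}
At $u=u_*$, the eigenvalues $a_1(u)<\dots<a_N(u)$ of $\lambda f_u(u)$ are real and distinct. We denote the associated left and right eigenvectors by $l_k$ and $r_k$, with $l_kr_k=1$. The $p$th field is genuinely nonlinear, and we normalize $r_p$ by $\mathrm{D}a_p\,r_p=1$.
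\end{Hypothesis}

For $|j|\le r$, let $A_j(u)$ be the derivative of $\lambda F$ at $(u,\dots,u)$ with respect to the argument with index $j$. The amplification matrix of the scheme is
\[
G(\xi,u)=1-(1-\rme^{-\rmi\xi})\sum_j A_j(u)\rme^{\rmi j\xi}.
\]

\begin{Hypothesis}\label{H2}
Near $(u_*,\dots,u_*)$, the flux $F$ has Lipschitz continuous second derivatives. There is a $c>0$ such that the spectral radius of $G(\xi,u_*)$ is at most $1-c\xi^2$ for $|\xi|\le\pi$.
\end{Hypothesis}

Since $\sum_jA_j=\lambda f_u$ has simple eigenvalues, $G$ can be diagonalized for $(\xi,u)$ near $(0,u_*)$ by a matrix that is analytic in $\xi$. Its eigenvalues are
\begin{equation}\label{gk}
g_k(\xi)=\exp\left(-\rmi a_k\xi-b_k\xi^2+\rmO(\xi^3)\right),\qquad
b_k=\tfrac12a_k(1-a_k)-l_k\Big(\sum_j jA_j\Big)r_k.
\end{equation}
Hypothesis~\ref{H2} gives $b_k>0$, and it therefore persists for $u$ near $u_*$. By a Lax $p$-shock near $u_*$, we mean a solution of $f(u_+)-f(u_-)=s(u_+-u_-)$ with $a_p(u_+)<\eta<a_p(u_-)$. For such a shock, we set
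\[
u_0=\frac{u_++u_-}{2},\qquad h=\frac{u_+-u_-}{2},\qquad \eps=-\frac{\mathrm{D}a_p(u_0)h}{2b_p(u_0)}.
\]
The jump condition gives $(\lambda f_u(u_0)-\eta)h=\rmO(|h|^3)$. Hence $\eps$ is positive and comparable to $|h|$, and
\begin{equation}\label{RH}
h=-2\eps\,b_p(u_0)r_p(u_0)+\rmO(\eps^3),\qquad \eta=a_p(u_0)+\rmO(\eps^2).
\end{equation}
The following theorem is our main result.

\begin{Theorem}\label{t:weak}
Assume Hypotheses~\ref{H1} and~\ref{H2}. There are a neighborhood of $u_*$ and a constant $C$ such that every Lax $p$-shock with $u_\pm$ in this neighborhood has a discrete profile $U$, and
\[
\|U-U_0\|_{H^1(\R)}\le C\eps^{3/2},\qquad U_0(x):=u_0+h\tanh(\eps x).
\]
No condition is imposed on $\eta$.
\end{Theorem}

Hypothesis~\ref{H2} holds, for instance, for the upwind scheme $\cF[v]=\lambda f(v)$ when $0<a_k<1$ for all $k$. It holds for the Godunov scheme when $0<|a_k|<1$ and each field is genuinely nonlinear or linearly degenerate. The Lax--Friedrichs scheme is not dissipative at $\xi=\pi$. However, $U$ is a profile for it with speed $\eta$ precisely when $U(2\,\cdot)$ is a profile with speed $(1+\eta)/2$ for the upwind scheme $\cF[v]=(v+\lambda f(v))/2$. Thus, all weak Lax $p$-shocks have Lax--Friedrichs profiles when $\max|a_k|<1$.

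Our second result concerns shocks of any amplitude for the modified Lax--Friedrichs scheme
\begin{equation}\label{mLF}
\cF[v](x)=\frac\lambda2\big(f(v(x))+f(v(x+1))\big)-b\big(v(x+1)-v(x)\big),\qquad 0<b<\frac12.
\end{equation}
Let $\bar u(x-st)$ be a travelling wave of $u_t+f(u)_x=bu_{xx}$ with limits $u_\pm$, and let $\bar A:=f_u(\bar u)-s$. We call $\bar u$ a \emph{viscous Lax profile} if each of the matrices $\bar A(\pm\infty)$ has real, distinct, nonzero eigenvalues, and exactly $N-1$ of these $2N$ eigenvalues are outgoing. Here, an eigenvalue $c$ of $\bar A(\pm\infty)$ is \emph{outgoing} if $\pm c>0$, and \emph{incoming} otherwise.

\begin{Definition}\label{d:spec}
A viscous Lax profile is \emph{spectrally stable} if the following holds.
\begin{enumerate}[\bf (S1)]
\item For $\Re\sigma\ge0$ and $\sigma\ne0$, the equation $\sigma v+(\bar Av)'=bv''$ has no nonzero solution in $L^2$.
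\item For $\sigma=0$, its solutions in $L^2$ are the multiples of $\bar u'$.
\item The $N-1$ outgoing eigenvectors and $u_+-u_-$ are linearly independent.
\end{enumerate}
\end{Definition}

These are the usual conditions for the stability of viscous shocks \cite{ZH,KK}.

\begin{Theorem}\label{t:strong}
Let $\bar u$ be a spectrally stable viscous Lax profile. There are constants $\lambda_0,C>0$ such that the scheme \eqref{mLF} has a discrete profile $U$ for every $0<\lambda\le\lambda_0$, and
\[
\|U-U_0\|_{H^1(\R)}\le C\lambda^{1/2},\qquad U_0(x):=\bar u(\lambda x).
\]
\end{Theorem}

The profiles attract nearby solutions of the scheme, again for every speed.

\begin{Theorem}\label{t:stab}
Let $U$ be the profile constructed in Theorem~\ref{t:weak} or~\ref{t:strong}. There are constants $\delta,C>0$ such that, for all $\theta\in\R$ and all $\Phi^0\in\ell^2(\Z)$ with $\|\Phi^0\|_{\ell^2}\le\delta$, the solution of \eqref{scheme} with $u^0=U(\cdot+\theta)+\nabla\Phi^0$ exists for all $n\geq0$ and satisfies
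\[
\sum_{n\ge0}\|u^n-U(\cdot+\theta-n\eta)\|_{\ell^2}^2\le C\|\Phi^0\|_{\ell^2}^2.
\]
\end{Theorem}

Nonlinear stability of weak discrete shocks was proved in \cite{LX} for rational speeds and in \cite{LY2} for Diophantine speeds. The latter paper allows perturbations of nonzero mass, which Theorem~\ref{t:stab} does not. We refer to \cite{Godillon,Coeuret} for the linear theory of stationary profiles of large amplitude.

Our profiles approach their end states in $L^2$. The last theorem shows that this is optimal, so that no construction based on integrable tails can reach all speeds. Let $\mathcal{L}$ be the dense $G_\delta$ set of irrational $\eta$ for which $\dist(m\eta,\Z)<\rme^{-m^2}$ for infinitely many $m\in\mathbb{N}$.

\begin{Theorem}\label{t:sharp}
Consider the upwind scheme with $\lambda=1$ for
\begin{equation}\label{example}
f(u,v)=\Big(-\log\frac{1+\rme^{-u}}{2},\ \rme^u+\frac v4\Big),
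\end{equation}
which satisfies Hypotheses~\ref{H1} and~\ref{H2} at the origin with $p=2$. Let $U$ be any discrete profile of a Lax $2$-shock near the origin with $\eta\in\mathcal{L}$. Then $U\notin BV(\R)$, and the difference between $U$ and the step function with the same limits does not lie in $L^q(\R)$ for any $1\le q<2$.
\end{Theorem}

Besides \cite{BSZ}, we draw on several earlier ideas. Integrating the equation and diagonalizing it along a weak profile goes back to Goodman \cite{Goodman}. For viscous shocks, a uniform resolvent bound from $L^1$ to $L^2$ for forcing in divergence form was obtained by Kreiss and Kreiss \cite{KK}; Proposition~\ref{p:lax} is a variant of it. The first component of \eqref{example} is the exactly solvable flux of Lax \cite{Lax}, and triangular systems were used to exhibit resonant tails in \cite{BBJ1,BBJ2}. Our contribution is to transfer the viscous bound to all Floquet modes of the scheme at once, and to show that it suffices for solving \eqref{profile}.

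Section~\ref{s:outline} describes the mechanism informally. We derive the viscous resolvent bounds in \S\ref{s:visc} and carry them over to the scheme in \S\ref{s:floq}. Theorems~\ref{t:weak} and~\ref{t:strong} are proved in \S\ref{s:exist}, Theorem~\ref{t:stab} in \S\ref{s:stab}, and Theorem~\ref{t:sharp} in \S\ref{s:sharp}. Remaining questions are collected in \S\ref{s:summary}.

\section{Outline of the method}\label{s:outline}

The discussion in this section is formal and is not used in the proofs.

\subsection{Small divisors as Floquet exponents}

The linearization of \eqref{profile} at an end state has the symbol $\rme^{-\rmi\eta\xi}-G(\xi,u_\pm)$. At $\xi=2\pi m$, it equals $\rme^{-2\pi\rmi m\eta}-1$. These numbers accumulate at zero when $\eta$ is irrational, and they can do so arbitrarily fast.

To interpret them, write a correction to $U_0$ as $v(x)=\sum_m\rme^{2\pi\rmi mx}v_m(x)$ with slowly varying $v_m$. At the grid points $x=j-n\eta$, the $m$th term is $\rme^{\sigma_mn}v_m(j-n\eta)$, where
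\[
\sigma_m=-2\pi\rmi m\eta \mod 2\pi\rmi.
\]
This is a Floquet mode with exponent $\sigma_m$. On long waves, the scheme acts like a viscous conservation law, so $v_m$ should solve the resolvent equation of a viscous shock at $\sigma=\sigma_m$. In \cite{BSZ}, time is continuous, and only one mode is close to the origin. Here, time is sampled, and aliasing brings infinitely many modes there.

\subsection{The critical space for the tails}

An outgoing characteristic with relative speed $c>0$ and viscosity $b$ contributes the slow spatial eigenvalue $\nu(\sigma)=-\sigma/c+b\sigma^2/c^3+\rmO(\sigma^3)$. Since the scheme is conservative, all forcing terms are differences. The relevant kernel is therefore a derivative of the resolvent kernel, and its slow part gains a factor $|\sigma|$, as in \cite[Theorem~5]{BSZ}. For $\sigma\in\rmi\R$, a flux error of unit mass thus produces a tail of modulus
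\[
|\sigma|\,\rme^{-b|\sigma|^2x/c^3},\qquad x>0,
\]
whose $L^q$ norm is of order $|\sigma|^{1-2/q}$. For $q=1$, we see the small divisor. For $q=2$, it has disappeared. On the other hand, the nonlinear part of the flux is quadratic and maps $L^2$ back into $L^1$. A contraction argument should therefore close in $L^2$, whatever the exponents $\sigma_m$ are.

We shall write $v=\nabla\Phi$, which removes the pole caused by translations. We shall also move all exponents slightly into the right half-plane, and undo this shift only after the nonlinear problem has been solved.

\section{Bounds for the viscous resolvent}\label{s:visc}

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\R)$. Given $\gamma>0$ and positive weights $\kappa=(\kappa_1,\dots,\kappa_N)$, we set
\[
[\psi]_\kappa:=\|\psi'\|+\gamma^{1/2}\|\psi\|+\sum_k\kappa_k^{1/2}\|\psi_k\|_{L^\infty},\qquad
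[H]^*_\kappa:=\sup_{[\phi]_\kappa\le1}|\langle H,\phi\rangle|.
\]
A number as subscript means that all weights equal this number. We call a pair of matrices $(A(y),B)$ \emph{$\kappa$-admissible} with constant $C$ if
\begin{equation}\label{adm}
[\psi]_\kappa\le C[\sigma\psi+A\psi'-B\psi'']^*_\kappa
\qquad\text{for all }\psi\in H^2\text{ and all }\sigma\text{ with }\gamma=\Re\sigma>0.
\end{equation}
Rescaling $y$ and $\sigma$ shows that, if $(A(y),B)$ is $1$-admissible, then $(\eps A(\eps y),B)$ is $\eps$-admissible with the same constant. Multiplying $A$ and $B$ by a number from a compact subset of $(0,\infty)$ changes the constant by a bounded factor.

\subsection{Noncharacteristic scalar modes}

For constants $c\in\R\setminus\{0\}$ and $b>0$, the kernel of $(\sigma+c\partial_y-b\partial_y^2)^{-1}$ is
\[
\cG_\sigma(y)=\frac{\rme^{\nu_\mp y}}{\omega}\quad\text{for }\pm y\ge0,\qquad
\nu_\pm=\frac{c\pm\omega}{2b},\qquad \omega=\sqrt{c^2+4b\sigma}.
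\]
Since $\Re\omega>|c|$ for $\Re\sigma>0$, we have
\begin{equation}\label{kernel}
|\cG_\sigma(y)|\le\frac1{|c|}\min\{1,\rme^{cy/b}\}.
\end{equation}

\begin{Lemma}\label{l:scalar}
The pair $(c,b)$ is $1$-admissible, uniformly for $|c|$ and $b$ in compact subsets of $(0,\infty)$.
\end{Lemma}

\begin{proof}
If $\sigma\psi+c\psi'-b\psi''=H$, then
\begin{equation}\label{energy}
\gamma\|\psi\|^2+b\|\psi'\|^2=\Re\langle H,\psi\rangle.
\end{equation}
For $\psi=\cG_\sigma$, the right-hand side is $\Re\cG_\sigma(0)\le1/|c|$. Together with \eqref{kernel}, this gives $[\cG_\sigma]_1\le C$ uniformly in $\sigma$. For general $H$, it follows that $\|\psi\|_{L^\infty}=\|\cG_\sigma*H\|_{L^\infty}\le C[H]_1^*$. Now \eqref{energy} yields $[\psi]_1^2\le C[H]_1^*[\psi]_1$.
\end{proof}

\begin{Corollary}\label{c:trans}
The pair $(\tilde c(y),b)$ is $1$-admissible, with the same uniformity, if $\tilde c$ is real and $\delta_1:=\|\tilde c-c\|_{L^\infty}+\|\tilde c'\|$ is sufficiently small.
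\end{Corollary}

\begin{proof}
Introduce the variable $Y$ by $\rmd Y/\rmd y=J:=c/\tilde c$. The norms $[\cdot]_1$ in $y$ and in $Y$ are equivalent. So are their duals, because multiplication by $J^{\pm1}$ is bounded for $[\cdot]_1$. The operator becomes $\sigma+c\partial_Y-bJ\partial_YJ\partial_Y$. An integration by parts gives $[J(J\psi_Y)_Y-\psi_{YY}]_1^*\le C\delta_1\|\psi_Y\|$, and this term can be absorbed in Lemma~\ref{l:scalar}.
\end{proof}

\subsection{Lax profiles}

\begin{Proposition}\label{p:lax}
Let $\bar u$ be a spectrally stable viscous Lax profile, and let $\mu>0$ be sufficiently small. There are constants $\delta_1,C>0$ such that $(A,b)$ is $1$-admissible with constant $C$ for each real $A\in C^1$ with
\[
|A(y)-\bar A(y)|+\rme^{2\mu|y|}|A'(y)-\bar A'(y)|\le\delta_1,\qquad y\in\R.
\]
\end{Proposition}

\begin{proof}
The end states are hyperbolic equilibria of the travelling-wave equation. We can therefore take $\mu$ so small that $|\bar A'|\le C\rme^{-2\mu|y|}$ and that $2b\mu<|c|$ for all eigenvalues $c$ of $\bar A(\pm\infty)$. For small $\delta_1$, the limits $A_\pm$ of $A$ have real, distinct, nonzero eigenvalues, so Lemma~\ref{l:scalar} applies to $(A_\pm,b)$ after diagonalization.

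Let $\chi_++\chi_-=1$ be a smooth partition of unity with $\chi_\pm=1$ for $\pm y\ge1$. If $\sigma\psi+A\psi'-b\psi''=H$, then
\begin{equation}\label{cut}
(\sigma+A_\pm\partial_y-b\partial_y^2)(\chi_\pm\psi)=\chi_\pm H+K_\pm,\qquad K_\pm=(B^\pm_1\psi)'+B^\pm_0\psi,
\end{equation}
where $|B^\pm_0|+|B^\pm_1|+|(B^\pm_1)'|\le C\rme^{-2\mu|y|}$. Hence,
\begin{equation}\label{far}
[\psi]_1\le C\big([H]_1^*+\|\rme^{-\mu|y|}\psi\|\big),\qquad
\|\rme^{\mu|y|}K_\pm\|_{L^1}\le C[\psi]_1.
\end{equation}

Suppose that the assertion fails. There is then a sequence $(A_n,\sigma_n,\psi_n)$ along which $\delta_1\to0$, $[\psi_n]_1=1$, and $[H_n]_1^*\to0$. A subsequence of $\psi_n$ converges locally uniformly to a bounded function $\psi$ with $\psi'\in L^2$, and $\psi\ne0$ by \eqref{far}. Testing the equation with a fixed $\phi\in C_c^\infty$ gives $|\sigma_n\langle\psi_n,\phi\rangle|\le C(1+|\sigma_n|^{1/2})$. Thus $\sigma_n$ is bounded, and we may assume that $\sigma_n\to\sigma$. The limit satisfies
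\[
\sigma\psi+\bar A\psi'-b\psi''=0,\qquad \Re\sigma\ge0.
\]
If $\sigma\ne0$, then (S1) gives $\psi'=0$ and therefore $\psi=0$, which is a contradiction.

If $\sigma=0$, then (S2) gives $\psi'=t\bar u'$ for some $t\in\mathbb{C}$. Consider a component of \eqref{cut} that belongs to an incoming eigenvalue at $+\infty$, so that $c<0$. By \eqref{kernel}, its kernel satisfies $|\cG_{\sigma_n}(y)|\le C\rme^{-\mu y}$ for all $y\in\R$. Lemma~\ref{l:scalar} and \eqref{far} show that this component of $\chi_+\psi_n(y)$ is bounded by $C[H_n]_1^*+C\rme^{-\mu y}$. Letting $n\to\infty$ and then $y\to\infty$, we find that $\psi(+\infty)$ lies in the span of the outgoing eigenvectors at $+\infty$. The same argument applies at $-\infty$. Since $\psi(+\infty)-\psi(-\infty)=t(u_+-u_-)$, condition (S3) gives $t=0$ and $\psi(\pm\infty)=0$. Thus $\psi=0$, which is again a contradiction.
\end{proof}

The proposition applies to the Burgers profile, for which $N=1$, $b=1$ and $\bar A=-2\tanh y$. Conditions (S2) and (S3) are immediate. If $v$ is as in (S1), then $\psi=(v'-\bar Av)/\sigma$ lies in $H^2$, has derivative $v$, and satisfies $\Re\sigma\|\psi\|^2+\|\psi'\|^2+\|\psi\sech\|^2=0$. Hence $v=0$.

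\section{Floquet decomposition and bounds for the discrete resolvent}\label{s:floq}

We treat Theorems~\ref{t:weak} and~\ref{t:strong} together and refer to them as the weak and the strong case. In the strong case, we set $\eps:=\lambda$. Let
\[
\alpha:=|u_+-u_-|,\qquad w(x):=(1+\eps^2x^2)^{-1},\qquad Tv(x):=v(x+1).
\]
In both cases, $|\partial_x^iU_0|\le C\alpha\eps^iw$ for $i=1,2,3$. The first derivatives of the flux in $\cF$ are bounded, while its second derivatives and their Lipschitz constants are $\rmO(\eps/\alpha)$. We shall often use that $w(x+y)\le2(1+y^2)w(x)$. In \S\ref{s:floq} and \S\ref{s:exist}, constants are independent of $\eps$, $\eta$ and, in the weak case, $u_\pm$.

Let $|v|_q$ be the $\ell^q$ norm of the sequence $(\|v\|_{L^2(j,j+1)})_{j\in\Z}$. The Sobolev and Cauchy--Schwarz inequalities give
\begin{equation}\label{product}
|uv|_1\le C\|u\|_{H^1}\|v\|.
\end{equation}
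For $z\in\mathbb{C}$ with $\gamma:=\log|z|>0$, the discrete counterparts of the norms in \S\ref{s:visc} are
\[
\|v\|_\kappa:=\|\nabla v\|+\gamma^{1/2}\|v\|+\sum_k\kappa_k^{1/2}|v_k|_\infty,\qquad
\|H\|_\kappa^*:=\sup_{\|v\|_\kappa\le1}|\langle H,v\rangle|.
\]
Given a function $V$, we write the derivative of $\cF$ at $V$ as $\cF'[V]=\sum_jA_j^V(x)T^j$ and define
\[
L_z\Phi:=z\Phi(\cdot-\eta)-\Phi+\cF'[V]\nabla\Phi.
\]
Thus, $L_z\Phi=((z-P)\Phi)(\cdot-\eta)$, where $P$ is the time step of the integrated linearized scheme in the moving frame. For the functions $V$ below, $P$ is uniformly bounded on $L^2$, and we fix $z_0>2$ larger than this bound. The aim of this section is the following estimate.

\begin{Theorem}\label{t:res}
There is a constant $C$ with the following property. Let $K>0$, let $\eps$ be sufficiently small depending on $K$, and assume that $\|V-U_0\|_{H^1}\le K\alpha\eps^{1/2}$. Then $L_z$ is invertible on $L^2(\R)$ for $|z|>1$, and
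\begin{equation}\label{res}
\|\Phi\|_\eps\le C\|L_z\Phi\|_\eps^*\le C\eps^{-1/2}|L_z\Phi|_1
\qquad\text{for }\Phi\in L^2(\R),\quad 1<|z|\le z_0.
\end{equation}
\end{Theorem}

\subsection{Negligible terms}

Let $\eps\le\kappa_k\le1$ and $1<|z|\le z_0$. Since $\sum_j\sup_{[j,j+1]}w\le C/\eps$, we have
\begin{equation}\label{basic}
\|v\|_\kappa\le C\|v\|,\qquad \|H\|\le C\|H\|_\kappa^*,\qquad \|\nabla H\|_\kappa^*\le\|H\|,\qquad \|wv\|\le C\eps^{-1}\|v\|_\kappa.
\end{equation}
We call a matrix function $\beta$ \emph{slow} if $|\beta|\le C\eps$ and $|\beta'|\le C\eps^2w$. In this case, \eqref{basic} gives $\|\nabla(\beta^*\phi)\|\le C\eps\|\phi\|_\kappa$. By duality, and by the same computation with derivatives in place of differences,
\begin{equation}\label{slow}
\|\beta\nabla v\|_\kappa^*\le C\eps\|v\|,\qquad [\beta v']_\kappa^*\le C\eps\|v\|.
\end{equation}
We call an operator \emph{negligible} if its norm from $\|\cdot\|_\kappa$ to $\|\cdot\|_\kappa^*$ is $\rmO(\eps^{1/2})$.

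\begin{Lemma}\label{l:negl}
For fixed $j$, the following operators are negligible:
\begin{enumerate}[(i)]
\item $\beta(T^j-1)\nabla$ with $\beta$ slow;
\item $MT^j\nabla$ with $|M|\le C\eps^2w$ or $\|M\|_{H^1}\le C\eps^{3/2}$;
\item multiplication by a matrix whose $k$th row is $\rmO(\kappa_k\eps^2w)$ for each $k$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Since $T^j-1$ is $\nabla$ times a finite sum of shifts, (i) follows from \eqref{slow}. In (ii), we have $|Mv|_1\le C\eps^{3/2}\|v\|$, and $\|\cdot\|_\kappa^*\le\eps^{-1/2}|\cdot|_1$. In (iii), the $k$th row applied to $\Psi$ and paired with $\phi_k$ is bounded by $C\kappa_k\eps|\Psi|_\infty|\phi_k|_\infty\le C\eps^{1/2}\|\Psi\|_\kappa\|\phi\|_\kappa$.
\end{proof}

\subsection{Floquet modes}\label{s:modes}

We use the convention $\hat v(\xi)=\int\rme^{-\rmi\xi x}v\,\rmd x$. Fix an even, smooth function $\hat\rho_1$ with values in $[0,1]$ that equals one on $[-1,1]$ and vanishes outside $[-2,2]$. For $0<\delta<1$, let $\rho(y)=\delta\rho_1(\delta y)$. The Floquet modes $\Psi^\sharp=(\psi_m)_{m\in\Z}$ of $\Psi\in L^2(\R)$, and the adjoint map $\psi\mapsto\psi^\flat$, are defined by
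\[
\hat\psi_m(\zeta)=\hat\rho(\zeta)\hat\Psi(2\pi m+\zeta),\qquad
\widehat{\psi^\flat}(2\pi m+\zeta)=\hat\rho(\zeta)\hat\psi_m(\zeta)\quad(|\zeta|\le\pi).
\]
Computing Fourier coefficients in $\theta$, we find
\begin{equation}\label{poisson}
\sum_m\psi_m(y)\rme^{2\pi\rmi m\theta}=\sum_j\rho(y-j-\theta)\Psi(j+\theta).
\end{equation}
Thus, $\Psi^\sharp$ interpolates $\Psi$ on each grid $\Z+\theta$ and is periodic in the offset $\theta$. Taking the $L^2(0,1)$ norm in $\theta$, and then dualizing, we obtain
\begin{equation}\label{pointwise}
\|\Psi^\sharp(y)\|_{\ell^2}\le\sum_j\tilde\rho(y-j)\|\Psi\|_{L^2(j,j+1)},\qquad
\|\psi^\flat\|_{L^2(j,j+1)}\le\int_\R\tilde\rho(y-j)\|\psi(y)\|_{\ell^2}\,\rmd y,
\end{equation}
where $\tilde\rho(y)=C\delta(1+\delta|y|)^{-6}$.

The norm of a sequence of modes is understood as the $\ell^2$ sum of the norms of its members. Plancherel's theorem, \eqref{pointwise} and duality then give
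\begin{equation}\label{sharpflat}
\|\partial_y\Psi^\sharp\|\le C\|\nabla\Psi\|,\qquad
\|\psi^\flat\|_\kappa\le C[\psi]_\kappa,\qquad
[H^\sharp]_\kappa^*\le C\|H\|_\kappa^*,
\end{equation}
with $C$ independent of $\delta$. Constants that depend on $\delta$ are denoted by $C_\delta$.

\begin{Lemma}\label{l:comm}
If $\beta$ is slow and $\psi=\Psi^\sharp$, then $[(\beta\nabla\Psi)^\sharp-\beta\psi']_\kappa^*\le C_\delta\eps\|\nabla\Psi\|$.
\end{Lemma}

\begin{proof}
Let $v=\nabla\Psi$. Since $|\beta(x)-\beta(y)|\le C\eps^2w(x)(1+|x-y|)^3$, formula \eqref{poisson} gives
\[
\|(\beta v)^\sharp-\beta v^\sharp\|_{L^1(\R,\ell^2)}\le C_\delta\eps^2|wv|_1\le C_\delta\eps^{3/2}\|v\|.
\]
The norm $[\cdot]_\kappa^*$ of this term is larger by at most a factor $\eps^{-1/2}$. Next, $1-\rme^{-\rmi\zeta}=\rmi\zeta+\rmO(\zeta^2)$ shows that $v^\sharp=\psi'+\phi'$ with $\|\phi\|\le C\|\psi'\|$. We apply \eqref{slow} to $\beta\phi'$.
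\end{proof}

We can now pass from the viscous to the discrete problem. Let $g(\xi)$ be a bounded $2\pi$-periodic matrix symbol with Fourier multiplier $g(D)$. We assume that, with uniform constants,
\begin{equation}\label{gass}
\begin{aligned}
&g(\xi)=\diag\exp\big(-\rmi a_k\xi-b_k\xi^2+\rmO(\xi^3)\big)&&\text{for }|\xi|\le\delta_0,\\
&|(z-g(\xi))^{-1}|\le C_\delta&&\text{for }|z|\ge1,\ \delta\le|\xi|\le\pi,\text{ and each }\delta>0,
\end{aligned}
\end{equation}
where $a_k$ and $b_k$ are bounded.

\begin{Proposition}\label{p:transfer}
Assume \eqref{gass}, let $\beta$ be slow, and suppose that $(\diag(a_k-\eta)+\beta(y),\diag b_k)$ is $\kappa$-admissible with a uniform constant. For small $\eps$, the operator
\begin{equation}\label{Mz}
M_z\Psi:=z\Psi(\cdot-\eta)-g(D)\Psi+\beta\nabla\Psi
\end{equation}
satisfies $\|\Psi\|_\kappa\le C\|M_z\Psi\|_\kappa^*$ for all $\Psi\in L^2$ and $1<|z|\le z_0$.
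\end{Proposition}

\begin{proof}
Let $H=M_z\Psi$ and $\psi=\Psi^\sharp$, where $\delta\le\delta_0/2$ is small. The multiplier that sends $\Psi$ to $\Psi-\psi^\flat$ vanishes for $\dist(\xi,2\pi\Z)\le\delta$. Hence, \eqref{gass} and \eqref{basic} give
\begin{equation}\label{high}
\|\Psi-\psi^\flat\|_\kappa\le C\|\Psi-\psi^\flat\|\le C_\delta\big(\|H\|_\kappa^*+\eps\|\nabla\Psi\|\big).
\end{equation}

Define the Floquet exponents by $\rme^{\sigma_m}=z\rme^{-2\pi\rmi m\eta}$ with $|\Im\sigma_m|\le\pi$, so that $\Re\sigma_m=\gamma$. Set $Q:=(H-\beta\nabla\Psi)^\sharp$. The $k$th component of the $m$th mode satisfies
\begin{equation}\label{mode}
\rme^{-\rmi\eta\zeta}\big(\rme^{\sigma_m}-\rme^{-s_k(\zeta)}\big)\hat\psi_{m,k}=\hat Q_{m,k},\qquad
s_k(\zeta)=\rmi(a_k-\eta)\zeta+b_k\zeta^2+\rmO(\zeta^3).
\end{equation}
We write $\sigma$ for multiplication of the $m$th mode by $\sigma_m$. A first consequence of \eqref{mode} is
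\begin{equation}\label{sigmapsi}
\|\sigma\psi\|\le C\|(\rme^\sigma-1)\psi\|\le C(\|H\|+\|\nabla\Psi\|).
\end{equation}
Next, multiply \eqref{mode} by
\[
\rme^{\rmi\eta\zeta}\frac{\sigma_m+s_k}{\rme^{\sigma_m}-\rme^{-s_k}}=q_0(\sigma_m)+\rmi\zeta\,q_{1,k}(\sigma_m,\zeta),\qquad q_0(\sigma):=\frac{\sigma}{\rme^\sigma-1}.
\]
The quotient is analytic in $(\sigma_m,s_k)$ for $|\Im(\sigma_m+s_k)|<2\pi$. Therefore, $q_0$ and $q_1$ are bounded for $|\zeta|\le2\delta$, uniformly in $m$, and $|q_0(\sigma)-1|\le C|\sigma|$. We arrive at
\begin{align*}
&\sigma\psi+(\diag(a_k-\eta)+\beta)\psi'-\diag(b_k)\psi''\\
&\qquad=q_0H^\sharp+\partial_y(q_1Q)-q_0\big((\beta\nabla\Psi)^\sharp-\beta\psi'\big)-\beta\big((q_0-1)\psi\big)'+\phi',
\end{align*}
where $\phi$ comes from the term $\rmO(\zeta^3)$ and satisfies $\|\phi\|\le C\delta\|\psi'\|$.

We estimate the right-hand side in $[\cdot]_\kappa^*$. The first term is covered by \eqref{sharpflat}, the second by $\|Q\|\le C(\|H\|+\eps\|\nabla\Psi\|)$, the third by Lemma~\ref{l:comm}, and the fourth by \eqref{slow} and \eqref{sigmapsi}. Applying \eqref{adm} to each mode and summing, we obtain
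\[
[\psi]_\kappa\le C\|H\|_\kappa^*+(C\delta+C_\delta\eps)\|\nabla\Psi\|.
\]
With \eqref{sharpflat} and \eqref{high}, this gives $\|\Psi\|_\kappa\le C_\delta\|H\|_\kappa^*+(C\delta+C_\delta\eps)\|\Psi\|_\kappa$. We choose first $\delta$ and then $\eps$ small.
\end{proof}

\subsection{Proof of Theorem~\ref{t:res}}

It suffices to prove the first inequality in \eqref{res}. Indeed, it implies $\gamma\|\Phi\|\le C\|(z-P)\Phi\|$. Boundary points of the spectrum are approximate eigenvalues, so none of them lies in $1<|z|\le z_0$, and the spectral radius of $P$ is at most one.

Since $\|T^iV-U_0\|_{H^1}\le(K+C)\alpha\eps^{1/2}$ for $|i|\le r$, we have $\|A_j^V-A_j(U_0)\|_{H^1}\le C(1+K)\eps^{3/2}$. By Lemma~\ref{l:negl}(ii), we may replace $A_j^V$ by $A_j(U_0)$.

\paragraph{The strong case.} Take $\kappa_k=\eps$ for all $k$. By Lemma~\ref{l:negl}(i), $L_z$ differs by a negligible operator from \eqref{Mz} with
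\[
g(\xi)=1-2b(1-\cos\xi),\qquad \beta(x)=\eps f_u(\bar u(\eps x)).
\]
Condition \eqref{gass} holds with $a_k=0$ and $b_k=b$, since $0<b<\frac12$. The pair in Proposition~\ref{p:transfer} is $(\eps\bar A(\eps y),b)$, which is $\eps$-admissible by Proposition~\ref{p:lax}. This proves \eqref{res}.

\paragraph{The weak case.} Take $\kappa_p=\eps$ and $\kappa_k=1$ for $k\ne p$. Let $R(x)$ be the matrix with columns $r_k(U_0(x))$, and set
\[
\Lambda(x)=\diag a_k(U_0(x)),\qquad \tilde A_j=R^{-1}A_j(U_0)R,\qquad\text{so that}\quad \sum_j\tilde A_j=\Lambda.
\]
We have $|R'|\le C\eps^2w$ and $|R''|\le C\eps^3w$. Hence, $R(x-\eta)^{-1}R(x)=1+\eta R^{-1}R'+\rmO(\eps^3w)$ and
\[
T^j\nabla(R\Psi)=R\,T^j\nabla\Psi+R'\Psi+\rmO(\eps^3w)\Psi+\sum_{|i|\le r}\rmO(\eps^2w)T^i\nabla\Psi.
\]
Up to negligible terms, we therefore have
\[
R(\cdot-\eta)^{-1}L_z(R\Psi)=z\Psi(\cdot-\eta)-\Psi+\sum_j\tilde A_jT^j\nabla\Psi+(\Lambda-\eta)R^{-1}R'\Psi.
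\]
The last term is negligible by Lemma~\ref{l:negl}(iii), because $|a_k(U_0)-\eta|\le C\kappa_k$. Each matrix $\tilde A_j-\tilde A_j(0)$ is slow. By Lemma~\ref{l:negl}(i), we are left with \eqref{Mz} for the symbol $R(0)^{-1}G(\xi,u_0)R(0)$ and for $\beta=\Lambda-\Lambda(0)$.

For $|\xi|\le\delta_0$, this symbol is diagonalized by a matrix $S(\xi)=1+\rmO(\xi)$. We set $S=1$ for $\delta_0<|\xi|\le\pi$ and extend $S$ periodically. Then $S(D)^{\pm1}-1$ is $\nabla$ times a bounded multiplier. By \eqref{basic}, the operators $S^{\pm1}$ and their adjoints are bounded for $\|\cdot\|_\kappa$. Moreover,
\[
S^{-1}\beta\nabla S-\beta\nabla=(S^{-1}-1)\beta S\nabla+\beta\nabla(S-1)
\]
is negligible by \eqref{basic} and \eqref{slow}. Consequently, $S^{-1}R(\cdot-\eta)^{-1}L_zRS$ differs by a negligible operator from \eqref{Mz}, where $g$ satisfies \eqref{gass} by \eqref{gk} and Hypothesis~\ref{H2}.

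The pair in Proposition~\ref{p:transfer} is now diagonal, with entries $(a_k(U_0(y))-\eta,\,b_k(u_0))$. For $k\ne p$, it is $1$-admissible by Corollary~\ref{c:trans}. For $k=p$, equation \eqref{RH} gives $a_p(U_0(y))-\eta=b_p\eps A(\eps y)$ with
\[
A(Y)=-2\tanh Y+\rmO(\eps),\qquad A'(Y)=(-2+\rmO(\eps))\sech^2Y.
\]
This entry is $\eps$-admissible by Proposition~\ref{p:lax} for the Burgers profile. For $\Phi=RS\Psi$, we conclude that
\[
\|\Psi\|_\kappa\le C\|R(\cdot-\eta)^{-1}L_z\Phi\|_\kappa^*.
\]
By \eqref{basic}, multiplication by a bounded matrix with derivative $\rmO(\eps^2w)$ is bounded from $\|\cdot\|_\kappa$ to $\|\cdot\|_\eps$. We apply this to $R$ and to the transpose of $R(\cdot-\eta)^{-1}$, and obtain \eqref{res}. \qed

\section{Existence of profiles}\label{s:exist}

\subsection{An approximate profile}

The residual of the approximate profile must be the difference of a localized function. We achieve this by removing all frequencies near $2\pi\Z\setminus\{0\}$.

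\begin{Lemma}\label{l:app}
There are real functions $U_1$ and $E$ such that
\begin{equation}\label{app}
U_1(\cdot-\eta)-U_1+\nabla\cF[U_1]=\nabla E
\end{equation}
and
\[
|U_1-U_0|\le C\alpha\eps w,\qquad |U_1'-U_0'|+|E|+|E'|\le C\alpha\eps^2w.
\]
\end{Lemma}

\begin{proof}
Define a real Schwartz function $\varphi$ by
\[
\hat\varphi(\xi)=\hat\rho_1(\xi/3)\,\frac{1-\rme^{-\rmi\eta\xi}}{1-\rme^{-\rmi\xi}}=\eta+\frac{\rmi}{2}\eta(1-\eta)\xi+\rmO(\xi^2),
\]
and let $\mathcal{E}[V]:=\cF[V]-\varphi*V-\lambda f(u_-)+\eta u_-$. If $|\partial_x^iV|\le C\alpha\eps^iw$ for $i=1,2,3$, then Taylor's theorem gives
\begin{equation}\label{taylor}
\mathcal{E}[V]=\lambda(f(V)-f(u_-))-\eta(V-u_-)-B(V)V'+\rmO(\alpha\eps^2w),\qquad
B:=\tfrac12\eta(1-\eta)-\sum_jjA_j.
\end{equation}
We choose $V$ so that $\mathcal{E}[V]=\rmO(\alpha\eps^2w)$. In the strong case, $B=b+\rmO(\eps)$, and the travelling-wave equation for $\bar u$ allows us to take $V=U_0$.

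In the weak case, let $V=U_0+\eps^2\sech^2(\eps x)\,e$ with $e\in\R^N$. As a function of $t=\tanh(\eps x)$, the expression $\lambda(f(U_0)-f(u_-))-\eta(U_0-u_-)$ vanishes at $t=\pm1$ and has second derivative $\lambda f_{uu}(u_0)[h,h]+\rmO(\eps^3)$. Using \eqref{RH}, we find that \eqref{taylor} becomes
\[
\mathcal{E}[V]=\eps^2\sech^2(\eps x)\Big((\lambda f_u-a_p)e-2b_p^2\lambda f_{uu}[r_p,r_p]+2b_pBr_p\Big)+\rmO(\eps^3w).
\]
Here, all coefficients are evaluated at $u_0$, and $\eta$ is replaced by $a_p$ in $B$. We have $l_p\lambda f_{uu}[r_p,r_p]=1$ by normalization and $l_pBr_p=b_p$ by \eqref{gk}. Hence, there is a bounded $e$ for which the bracket vanishes.

In both cases, set $U_1=\rho_1*V$ and $E=\mathcal{E}[U_1]$. The Fourier transform of $U_1$ is supported in $[-2,2]$, so $\nabla(\varphi*U_1)=U_1-U_1(\cdot-\eta)$. This is \eqref{app}. Since $\rho_1$ has mass one and vanishing first moment, $|U_1-V|+|U_1'-V'|\le C\alpha\eps^2w$, which gives the bounds on $U_1$ and $E$. Finally,
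\[
E'=\cF'[U_1]U_1'-\varphi*U_1'=(\lambda f_u(U_0)-\eta)U_0'+\rmO(\alpha\eps^2w)=\rmO(\alpha\eps^2w),
\]
where the last step uses \eqref{RH} in the weak case and $\lambda=\eps$ in the strong case.
\end{proof}

\subsection{Proof of Theorems~\ref{t:weak} and~\ref{t:strong}}

Let $L_z$ be the operator of \S\ref{s:floq} with $V=U_1$, and let $z\in(1,2]$ be real. We write $|H|_{1,1}:=|H|_1+|H'|_1$. Suppose that $L_z\Phi=H$ with $|H|_{1,1}<\infty$. Difference quotients show that $\Phi\in H^1$ and
\[
L_z\Phi'=H'-\sum_j(A_j^{U_1})'\,T^j\nabla\Phi.
\]
As $|(A_j^{U_1})'|\le C\eps^2w$, two applications of Theorem~\ref{t:res} yield
\begin{equation}\label{H1est}
\|\nabla\Phi\|_{H^1}+\eps^{1/2}\big(|\Phi|_\infty+|\Phi'|_\infty\big)\le C\eps^{-1/2}|H|_{1,1},
\end{equation}
uniformly in $z$.

Let $\cN(v):=\cF[U_1+v]-\cF[U_1]-\cF'[U_1]v$. With $v_t=tv+(1-t)\tilde v$, we have
\[
\cN(v)-\cN(\tilde v)=\sum_j\int_0^1\big(A_j^{U_1+v_t}-A_j^{U_1}\big)\,\rmd t\;T^j(v-\tilde v).
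\]
For $v$ and $\tilde v$ small in $H^1$, the integrand has $H^1$ norm at most $C(\eps/\alpha)\|v_t\|_{H^1}$. Therefore, \eqref{product} gives
\begin{equation}\label{Nest}
|\cN(v)-\cN(\tilde v)|_{1,1}\le C\frac\eps\alpha\big(\|v\|_{H^1}+\|\tilde v\|_{H^1}\big)\|v-\tilde v\|_{H^1}.
\end{equation}
Consider the map
\[
v\longmapsto-\nabla L_z^{-1}\big(E+\cN(v)\big)
\]
on the ball $\|v\|_{H^1}\le K\alpha\eps^{1/2}$ of real functions. Since $|E|_{1,1}\le C\alpha\eps$, the image of zero has norm at most $C\alpha\eps^{1/2}$. By \eqref{H1est} and \eqref{Nest}, the Lipschitz constant is at most $CK\eps$. For $K=2C$ and small $\eps$, the map thus has a fixed point $v_z=\nabla\Phi_z$, and
\begin{equation}\label{zeq}
z\Phi_z(\cdot-\eta)-\Phi_z+\cF[U_1+\nabla\Phi_z]-\cF[U_1]+E=0.
\end{equation}

By \eqref{H1est}, $\Phi_z$ is bounded in $H^1_{\mathrm{loc}}$ as $z\searrow1$. Along a subsequence, it converges locally uniformly to a function $\Phi$ that satisfies \eqref{zeq} with $z=1$ and $\|\nabla\Phi\|_{H^1}\le K\alpha\eps^{1/2}$. We apply $\nabla$ to this equation and insert \eqref{app}. The result is that $U:=U_1+\nabla\Phi$ solves the equation in \eqref{profile}, with
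\[
\|U-U_0\|_{H^1}\le C\alpha\eps^{1/2}.
\]
Functions in $H^1(\R)$ are continuous and vanish at infinity, so $U$ is a discrete profile. \qed

\section{Nonlinear stability}\label{s:stab}

We now fix the profile $U$ and allow constants to depend on it. After decreasing the threshold for $\eps$ once more, Theorem~\ref{t:res} applies with $V=U$. Let $P$ be the associated time step, and let $P_\pm$ be its limits at $\pm\infty$, which have the symbols $\rme^{\rmi\eta\xi}G(\xi,u_\pm)$. The dissipativity condition in Hypothesis~\ref{H2} holds at $u_\pm$. In the strong case, this follows for small $\lambda$ from $G=1-2b(1-\cos\xi)-\rmi\lambda f_u\sin\xi$. Moreover, $a_k(u_\pm)\ne\eta$ for all $k$.

\begin{Lemma}\label{l:smooth}
For each bounded interval $I$, we have
\[
\sum_{n\ge0}\Big(\|\nabla P_\pm^n\Phi\|^2+\|P_\pm^n\Phi\|_{L^2(I)}^2\Big)\le C\|\Phi\|^2.
\]
\end{Lemma}

\begin{proof}
Fix a small $\delta>0$. The part of $\Phi$ with frequencies $\dist(\xi,2\pi\Z)>\delta$ decays exponentially under $P_\pm$. On the remaining frequencies, we diagonalize $G$ and treat one component at a time. The bound on $\nabla P_\pm^n\Phi$ follows from $|g_k(\zeta)|\le\rme^{-c\zeta^2}$.

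For the local bound, let $\tau(\zeta)=\rme^{\rmi\eta\zeta}g_k(\zeta)$. In the notation of \S\ref{s:modes}, we have $P_\pm^n\Phi=(\psi^n)^\flat$ with
\[
\psi_m^n(y)=\frac{\rme^{2\pi\rmi mn\eta}}{2\pi}\int_{-\delta}^\delta\rme^{\rmi y\zeta}\tau(\zeta)^n\hat\Phi(2\pi m+\zeta)\,\rmd\zeta.
\]
We have $|\tau|<1$ for $\zeta\neq0$, and the derivative of $\arg\tau$ is close to $\eta-a_k\ne0$. The image of $\rmd\zeta$ under $\tau$ therefore gives mass $\rmO(t)$ to each sector of angle $t$, so it is a Carleson measure on the unit disk. Carleson's embedding theorem \cite[Chapter~II]{Garnett} states that then $\int_{-\delta}^\delta|\sum_nc_n\tau^n|^2\,\rmd\zeta\le C\sum_n|c_n|^2$. By duality, $\sum_n\|\psi^n(y)\|_{\ell^2}^2\le C\|\Phi\|^2$ for each $y$. The claim follows from \eqref{pointwise} and Minkowski's inequality.
\end{proof}

\begin{Lemma}\label{l:lin}
We have $\sum_{n\ge0}\|\nabla P^n\Phi\|^2\le C\|\Phi\|^2$ for all $\Phi\in L^2(\R)$.
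\end{Lemma}

\begin{proof}
For $1<|z|\le2$, let $\Theta_\pm=(z-P_\pm)^{-1}\Phi$ and $\Theta=1_+\Theta_++1_-\Theta_-$, where $1_\pm$ is the indicator function of $\R^\pm$. Then
\[
(z-P)\Theta=\Phi+H,\qquad H=\sum_\pm(1_\pm P_\pm-P1_\pm)\Theta_\pm.
\]
Since $A_j^U-A_j(u_\pm)\in H^1(\R^\pm)$, estimate \eqref{product} shows that, for a fixed interval $I$ around the origin,
\[
|H|_1+\|\nabla\Theta\|\le C\sum_\pm\big(\|\nabla\Theta_\pm\|+\|\Theta_\pm\|_{L^2(I)}\big).
\]
By Theorem~\ref{t:res}, the right-hand side also bounds $\|\nabla(z-P)^{-1}\Phi\|$. We square this inequality and integrate over the circle $|z|=\rme^\gamma$. Since $(z-P)^{-1}=\sum_nz^{-n-1}P^n$, and similarly for $P_\pm$, Parseval's identity and Lemma~\ref{l:smooth} give $\sum_n\rme^{-2\gamma n}\|\nabla P^n\Phi\|^2\le C\|\Phi\|^2$. It remains to let $\gamma\searrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:stab}]
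Let $U^n_j=U(j+\theta-n\eta)$, and denote by $P_\theta^{(n)}$ the solution operator on $\ell^2(\Z)$ of $\Phi^{n+1}=\Phi^n-\cF'[U^n]\nabla\Phi^n$. It is continuous in $\theta$, and it maps the restriction of $\Phi$ to $\Z+\theta$ to the restriction of $P^n\Phi$ to $\Z+\theta-n\eta$. Given $\phi\in\ell^2$, apply Lemma~\ref{l:lin} to the function that equals $\phi_j$ on $[j+\theta,j+\theta+t]$ and vanishes elsewhere. Dividing by $t$ and letting $t\searrow0$, we obtain from Fatou's lemma that
\begin{equation}\label{grid}
\sum_{n\ge0}\|\nabla P_\theta^{(n)}\phi\|_{\ell^2}^2\le C\|\phi\|_{\ell^2}^2\qquad\text{for all }\theta\in\R.
\end{equation}

The sequence $u^n=U^n+\nabla\Phi^n$ solves \eqref{scheme} if
\[
\Phi^{n+1}=\Phi^n-\cF[U^n+\nabla\Phi^n]+\cF[U^n]=:\Phi^n-\cF'[U^n]\nabla\Phi^n-\cN^n.
\]
Here, $\|\cN^n\|_{\ell^2}\le C\|\nabla\Phi^n\|_{\ell^2}^2$ as long as $\nabla\Phi^n$ is small. Let $D_m^2=\sum_{n\le m}\|\nabla\Phi^n\|_{\ell^2}^2$. Duhamel's formula, Minkowski's inequality and \eqref{grid} give
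\[
D_{m+1}\le C\|\Phi^0\|_{\ell^2}+C\sum_{n\le m}\|\cN^n\|_{\ell^2}\le C_1\big(\|\Phi^0\|_{\ell^2}+D_m^2\big),
\]
where we may take $C_1\geq1$. If $\|\Phi^0\|_{\ell^2}$ is small, induction shows that $D_m\le2C_1\|\Phi^0\|_{\ell^2}$ for all $m$.
\end{proof}

\section{Tails at Liouville speeds}\label{s:sharp}

In this section, we prove Theorem~\ref{t:sharp}. We write $f_1$ for the first component of \eqref{example}, $(U,V)$ for the profile, and $(u_\pm,v_\pm)$ for its limits. The characteristic speeds are $\frac14$ and $f_1'(u)=(1+\rme^u)^{-1}\in(0,1)$. A Lax $2$-shock near the origin has $d:=u_+-u_->0$, and its speed $\eta$ is close to $\frac12$. For fixed $d$, the speed sweeps out an interval as $u_-$ varies, so speeds in $\mathcal{L}$ occur for each small $d$.

\begin{Lemma}
If $\eta$ is irrational, then $U$ is a translate of $U_*:=u_-+\nabla\log Z$, where $Z(x)=1+\rme^{dx}$.
\end{Lemma}

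\begin{proof}
The jump condition gives $\frac12(Z(x)+\rme^{-u_-}Z(x-1))=\rme^{-f_1(u_-)}Z(x-\eta)$. Hence
\[
f_1(U_*)=f_1(u_-)+\log Z-\log Z(\cdot-\eta),
\]
and $U_*$ solves the first component of \eqref{profile}. For $t\in\R$, the difference $W=U-U_*(\cdot+t)$ satisfies
\begin{equation}\label{mono}
W(x-\eta)=(1-a(x))W(x)+a(x-1)W(x-1)
\end{equation}
with a continuous function $0<a<1$. Its positive part $W^+$ satisfies \eqref{mono} with $\le$ in place of equality. This says that $\int_{x-\eta}^xW^+-\int_{x-1}^xaW^+$ is nondecreasing in $x$. As this function vanishes at $\pm\infty$, it is zero, and $W^+$ solves \eqref{mono}.

If $W(x_0)>0$, it follows that $W>0$ at all points $x_0+j-n\eta$ with $0\le j\le n$. These points are dense in $\R$, so $W\ge0$. Thus, the closed sets $\{t:W\ge0\}$ and $\{t:W\le0\}$ cover $\R$. Neither is all of $\R$, because $U$ takes a value strictly between $u_-$ and $u_+$. Since $\R$ is connected, they intersect.
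\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
We may assume that $U=U_*$. Then $\rme^U=\rme^{u_-}+(\rme^{u_+}-\rme^{u_-})/(1+\rme^{-d(x-1)})$ is a logistic function. We differentiate the second component of \eqref{profile} in the sense of distributions and take Fourier transforms to get
\begin{equation}\label{Vhat}
\Delta(\xi)\,\widehat{V'}(\xi)=-(1-\rme^{-\rmi\xi})(\rme^{u_+}-\rme^{u_-})\rme^{-\rmi\xi}\frac{\pi\xi/d}{\sinh(\pi\xi/d)},\qquad
\Delta(\xi):=\rme^{-\rmi\eta\xi}-\frac{3+\rme^{-\rmi\xi}}4.
\end{equation}
Suppose that $V\in BV(\R)$, or that $V$ differs from a step function by an element of $L^q$ with $1\le q<2$. In the first case, $\widehat{V'}$ is bounded; in the second, the Hausdorff--Young inequality applies. Either way, $(1+|\xi|)^{-1}\widehat{V'}\in L^{q'}$ for some $2<q'\le\infty$.

Choose a large $m$ and an integer $j$ with $0<|m\eta-j|<\rme^{-m^2}$, and set $\zeta=2\pi(m\eta-j)/(\frac14-\eta)$. Then $\rme^{-\rmi\eta(2\pi m+\zeta)}=\rme^{-\rmi\zeta/4}$, so that $\Delta(2\pi m+\zeta)=\rmO(\zeta^2)$. Since $\Delta$ is Lipschitz continuous, the same bound holds on the interval of length $\zeta^2$ centered at this point. On this interval, \eqref{Vhat} gives $|\widehat{V'}|\ge\rme^{-Cm}/|\zeta|$, where $C$ depends on $d$. Therefore,
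\[
\|(1+|\xi|)^{-1}\widehat{V'}\|_{L^{q'}}\ge\rme^{-Cm}|\zeta|^{\frac2{q'}-1}.
\]
The right-hand side is unbounded as $m\to\infty$, which is a contradiction.
\end{proof}

\section{Summary and open problems}\label{s:summary}

We have shown that the existence of discrete profiles for weak Lax shocks in dissipative first-order schemes does not depend on the arithmetic of the speed. The same holds for spectrally stable shocks of any amplitude in the scheme \eqref{mLF} with small mesh ratio. The small divisors are Floquet exponents close to the essential spectrum of a viscous shock. They lengthen the tails of the profile and can destroy their integrability, but conservation reduces the amplitude by exactly the amount needed for a uniform bound in $L^2$.

Several questions remain. First, we have not proved that the profile is unique up to translation when $\eta$ is irrational. Second, Theorem~\ref{t:stab} does not cover perturbations of nonzero mass. These generate diffusion waves, which have the same scaling as the tails, and we do not know whether the position of the shock converges when $\eta$ is a Liouville number. Third, strong shocks with a mesh ratio of order one are not close to a viscous profile, and their Floquet modes are strongly coupled. Finally, Hypothesis~\ref{H2} excludes schemes of higher order as well as the Godunov scheme near sonic states.

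\end{document}
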